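\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{coro}{Corollary}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\numberwithin{equation}{section}

\title{\bf Interference alignment using finite channel extensions:\\ a quasi-polylogarithmic limit in the multi-beam case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Vector space interference alignment (IA) achieves $K/2$ degrees of freedom (DoF) on a $K$-user interference channel if it may use very many independent channel extensions. We study what it achieves with a given number $T$ of them, with no restriction on the number of users or of data streams. We prove that the total DoF of a SISO interference channel is at most $\exp(O((\log\log T)^3))$ for every $K$. The Cadambe--Jafar construction achieves order $\sqrt{\log T}$, so the logarithm of the best DoF is determined up to a polynomial. In particular, with polynomially many extensions the DoF is only $\exp(O((\log\log K)^3))$. The bound extends to MIMO channels, with a factor polynomial in the numbers of antennas. The proof transfers a scheme for generic channels to one test channel with entries $0,\pm1$. That channel is built from quantum-proof randomness extractors and analyzed by matroid intersection.
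\end{abstract}

\section{Introduction}

Interference alignment can give each of $K$ users half of the rate it would have alone, at high SNR. The known vector space schemes that do so code across exponentially many independent channel realizations, and a real system has far fewer. Sun and Luo \cite{SL} asked how much alignment gain remains when the number of channel extensions is polynomial in $K$, and studied the case of one data stream per user. This paper treats any number of streams, for independent extensions.

\subsection{Prior Work}

IA was introduced in \cite{MMK,CJ}. Cadambe and Jafar \cite{CJ} showed that the DoF of a SISO interference channel (IC) approaches $K/2$ as the number $T$ of independent extensions grows. A constant fraction of $K/2$ is reached with $T=2^{O(K^2)}$ (see \cite{OT} and the discussion in \cite{LO}). Read in the other direction, this gives DoF of order $\sqrt{\log T}$ when there are enough users.

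Without channel extensions, counting equations and variables shows that alignment at most doubles the DoF of a generic MIMO IC with equal numbers of antennas \cite{Yetis,RLL,BCT}. Sun and Luo \cite{SL} extended this to any number of independent extensions in the single beam case. They proved that at most $(M_t+M_r)T-1$ users can be served, so the single beam DoF of a SISO IC is below $2$. They also gave single beam bounds for dependent extensions.

Less has been published on the multi-beam case, where the gain of \cite{CJ} occurs. Bresler and Tse \cite{BT} solved it for $K=3$. For $K\ge4$, Li and \"Ozg\"ur \cite{LO} proved that the DoF is at most $\frac K2(1-\frac1{11\sqrt T})$, and refined the second term for large $K$ and $T$. Their bounds measure the gap to $K/2$ and stay above $0.45K$. Together with the limit on the number of users in \cite{SL}, they give only $O(\min\{K,T\})$.

\subsection{Contributions of This Work}

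\subsubsection{Overview of Contributions}

The results above leave the DoF with $T$ extensions anywhere between order $\sqrt{\log T}$ and order $T$. We show that it lies near the lower end. However many users and streams there are, it is at most quasi-polynomial in $\log T$. Thus no vector space scheme achieves a gain $K^{\alpha}$, for any fixed $\alpha>0$, with polynomially or even quasi-polynomially many independent extensions.

Two questions remain open. We do not close the gap between $\sqrt{\log T}$ and our bound, and we do not treat dependent extensions.

\subsubsection{Detailed Summary of Contributions}

(i) For a SISO IC with $T$ independent extensions, we bound the DoF by $\exp(O((\log\log T)^3))$, uniformly in $K$.

(ii) We prove the same bound, multiplied by $(M_tM_r)^{O(1)}$, for an $M_t\times M_r$ MIMO IC. This is a multi-beam counterpart of \cite[Theorem 3.1]{SL}.

(iii) Our method is to replace the full rank condition by a closed condition, so that the generic channel can be replaced by any channel we choose. We then design a channel on which alignment fails.

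The tools are borrowed. The scaling arguments follow Kempf and Ness \cite{KN}, Barthe \cite{Barthe} and Forster \cite{Forster}. Bounding rank by scaling and a second moment follows \cite{BDWY}. We use Edmonds' matroid theorems \cite{Schrijver}, and the random two-source extractors of Chor and Goldreich \cite{CG}. The main outside input is the theorem of De, Portmann, Vidick and Renner \cite{DPVR} that Trevisan's extractor \cite{Tre,RRV} is quantum-proof. We use it purely as a matrix inequality.

\section{System Model}

\subsection{Channel Model}

Write $[T]=\{1,\dots,T\}$ and call its elements \emph{slots}. The link from transmitter $j$ to receiver $k$ has the matrix $H_{kj}=\mathrm{diag}(H_{kj}^1,\dots,H_{kj}^T)$, with $M_r\times M_t$ blocks. We say that the $T$ extensions are \emph{independent} if all entries of all blocks have a joint density, over $\C$ or over $\mathbb R$. In the language of \cite{SL}, the diversity order is maximal. In a SISO IC, $M_t=M_r=1$.

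\subsection{IA Condition}

User $k$ sends $d_k\ge0$ streams, with beamformers $V_k\in\C^{M_tT\times d_k}$ and $U_k\in\C^{M_rT\times d_k}$. These may depend on all channel coefficients. They form a vector space IA scheme if
\begin{equation}\label{IA}
U_k^{\top}H_{kj}V_j=0\quad(k\ne j),\qquad \det(U_k^{\top}H_{kk}V_k)\neq0\quad(d_k\ge1).
\end{equation}
Conjugating $U_k$ gives the usual form with $U_k^H$. The DoF of the scheme is $\sum_kd_k/T$. We use the same letter for a beamformer and its column space.

Below, $\log$ has base $2$ and $C$ denotes absolute constants. For a Hermitian matrix $M$, $\Tr M_+$ is the sum of its positive eigenvalues. The norms $\|\cdot\|_1$ and $\|\cdot\|_F$ of a matrix are the trace and Frobenius norms.

\section{Main Results}

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Consider a $K$-user $M_t\times M_r$ MIMO IC with $T\ge3$ independent channel extensions. With probability one, every vector space IA scheme satisfies
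\[
\frac1T\sum_{k=1}^Kd_k\le C\,(M_tM_r)^C\exp\big(C(\ln\ln T)^3\big).
\]
\end{theorem}

The SISO case is proved in Section \ref{sec:proof} and the MIMO case in Appendix \ref{app:mimo}. For comparison we record what the construction of \cite{CJ} gives. It is not new, and a short proof is in Section \ref{sec:lower}.

\begin{proposition}\label{lower}
In a $K$-user SISO IC with $T$ independent extensions, with probability one some scheme has DoF at least $\frac16\min\{K,\lfloor\sqrt{\log_4T}\rfloor\}$.
\end{proposition}

The following is immediate from these two statements.

\begin{coro}
Consider SISO ICs with independent extensions.
\begin{enumerate}
\item[(a)] The best DoF $D(T)$ over all numbers of users satisfies
\[
\tfrac12\ln\ln T-O(1)\le\ln D(T)\le O\big((\ln\ln T)^3\big)\qquad(T\to\infty).
\]
\item[(b)] If $T\le\exp((\ln K)^a)$ for a fixed $a$, the DoF is at most $\exp(O((\ln\ln K)^3))$.
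\item[(c)] For large $D$, achieving DoF $D$ requires $T\ge\exp\exp(c(\ln D)^{1/3})$, where $c>0$ is absolute.
\end{enumerate}
\end{coro}

Remark: The exponent $3$ comes only from the seed length in Theorem \ref{dpvr}. Our bound is polynomial in $\log T$ and in the parameters $\sigma$ and $1/\kappa$ of Lemma \ref{ext}. Any improvement of that lemma therefore improves Theorem \ref{main}. See \cite{CW} for recent work on such extractors.

\section{Algebraic Tools}

\subsection{Review of Matroid Theory}

For a subspace $V\subseteq\C^T$ and $Z\subseteq[T]$, let $V|_Z$ be the projection of $V$ to the coordinates in $Z$. Then $r_V(Z)=\dim V|_Z$ is the rank function of a matroid. Put $V/Y=\{v\in V:v|_Y=0\}$, so that
\[
r_{V/Y}(Z)=r_V(Z\cup Y)-r_V(Y).
\]
For a positive integer $t$, call $A\subseteq[T]$ \emph{$t$-independent} for $V$ if $t\,r_V(Z)\ge|Z|$ for all $Z\subseteq A$. The case $t=1$ is independence. The union of a $t$-independent set and a $t'$-independent set is $(t+t')$-independent. We use three standard theorems \cite[Chapters 40--42]{Schrijver}.
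\begin{itemize}
\item[(E1)] A vector $x\ge0$ with $\sum_{l\in Z}x(l)\le r_V(Z)$ for all $Z$ is a convex combination of indicator vectors of independent sets.
\item[(E2)] The $t$-independent sets form a matroid, with rank function
$r_V^{(t)}(X)=\min_{Y\subseteq X}\big(t\,r_V(Y)+|X\setminus Y|\big)$.
\item[(E3)] A largest common independent set of two matroids with rank functions $\rho_1,\rho_2$ has size $\min_E(\rho_1(E)+\rho_2(E^c))$.
\end{itemize}
For subspaces $V_1,\dots,V_K,U_1,\dots,U_K$ of $\C^T$, define
\[
\Phi_t=\min_{X\subseteq[T]}\Big(\sum_jr^{(t)}_{V_j}(X)+\sum_kr^{(t)}_{U_k}(X^c)\Big).
\]
Note that $r_V^{(1)}=r_V$. Taking $Y=X$ or $Y=\emptyset$ in (E2) gives $\Phi_t\le t\Phi_1$ and $\Phi_t\le KT$.

\begin{lemma}\label{inter}
There are $t$-independent sets $A_j$ for $V_j$ and $B_k$ for $U_k$ such that each slot lies in as many $A_j$ as $B_k$, and $\sum_j|A_j|=\Phi_t$.
\end{lemma}
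\begin{proof}
Consider two matroids on the triples $(j,k,l)$. In the first, a set is independent if, for each $j$, its triples with that $j$ have distinct slots forming a $t$-independent set for $V_j$. The second is defined likewise with $k$ and $U_k$.

Given a set $E$ of triples, let $X$ consist of the slots that occur in $E$ with every $j$. A slot outside $X$ occurs in $E^c$ with every $k$. Hence $\rho_1(E)+\rho_2(E^c)\ge\Phi_t$. By (E3) there is a common independent set of size $\Phi_t$, and it gives the required sets.
\end{proof}

\subsection{Diagonal Scaling}

We use the fact that a smooth function on $\mathbb R^T$ that is bounded below has points with arbitrarily small gradient. For $\tau\in\mathbb R^T$, let $\Delta_\tau$ multiply slot $l$ by $e^{\tau_l/2}$.

\begin{lemma}\label{scale}
Let $U_1,\dots,U_r$ be matrices with $T$ rows, and let $x_k$ satisfy the hypothesis of (E1) for $U_k$. Put $\Omega_k=\Delta_\tau U_k(I+U_k^H\Delta_\tau^2U_k)^{-1/2}$ and $Q_k=\Omega_k\Omega_k^H$, so that $0\preceq Q_k\preceq I$. Then $\tau$ can be chosen to make the diagonal of $\sum_kQ_k$ arbitrarily close to $\sum_kx_k$.
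\end{lemma}
\begin{proof}
Expanding in principal minors gives
\[
\det(I+U_k^H\Delta_\tau^2U_k)=\sum_Zc_{k,Z}\exp\Big(\sum_{l\in Z}\tau_l\Big),
\]
where $c_{k,Z}\ge0$, and $c_{k,Z}>0$ for independent $Z$. By (E1), the function $\sum_k\big(\ln\det(I+U_k^H\Delta_\tau^2U_k)-\langle x_k,\tau\rangle\big)$ is bounded below. Its derivative in $\tau_l$ is $\sum_k(Q_k(l,l)-x_k(l))$.
\end{proof}

\begin{lemma}\label{frame}
Let $A\ne\emptyset$ be $t$-independent for $V$, and let $d=\lceil|A|/t\rceil$. There are vectors $e_l\in\C^d$, $l\in A$, with $\|e_l\|^2=1/t$ and $\sum_le_le_l^H\preceq I$, such that $\dim\mathrm{span}\{e_l:l\in Z\}\le r_V(Z)$ for all $Z\subseteq A$.
\end{lemma}
\begin{proof}
A generic $d$-dimensional subspace of $V|_A$ has rank function $\min\{r_V,d\}$. Apply Lemma \ref{scale} to a basis matrix of it, with $x(l)=1/t$ on $A$. The matrices $\Omega$ are contractions, so a sequence of them converges to a matrix whose rows have squared norm $1/t$. Take $e_l^H$ to be row $l$ of the limit. Ranks cannot increase in a limit.
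\end{proof}

The next lemma replaces the full rank condition in \eqref{IA} by a closed condition.

\begin{lemma}\label{special}
Suppose that \eqref{IA} is solvable with positive probability for a given $(d_1,\dots,d_K)$. Then it is solvable on a nonempty Zariski open set of complex channels. Moreover, for \emph{every} choice of block diagonal cross matrices $\hat H_{kj}$, there are subspaces $V_k,U_k$ of dimension $d_k$ such that:
\begin{enumerate}
\item[(a)] $U_k^\top\hat H_{kj}V_j=0$ for all $k\ne j$;
\item[(b)] if $P_j$ and $Q_k$ are the orthogonal projections onto $V_j$ and $U_k$, then the diagonal blocks of $\sum_jP_j$ and $\sum_kQ_k$ in each slot have equal traces.
\end{enumerate}
\end{lemma}
\begin{proof}
By Chevalley's theorem, the channels for which \eqref{IA} is solvable form a constructible set. It is Zariski dense, since it has positive probability. Hence it contains a nonempty Zariski open set, and is dense in the usual topology.

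Fix a solution of \eqref{IA}. Then $(\Delta_\tau^{-1}U_k,\Delta_\tau V_k)$ is a solution for the same channel, with the same determinants. Therefore
\[
0<|\det(U_k^\top H_{kk}V_k)|^2\le\|H_{kk}\|^{2d_k}\det(V_k^H\Delta_\tau^2V_k)\det(U_k^H\Delta_\tau^{-2}U_k).
\]
So $\sum_k\big(\ln\det(V_k^H\Delta_\tau^2V_k)+\ln\det(U_k^H\Delta_\tau^{-2}U_k)\big)$ is bounded below. Its derivative in $\tau_l$ is the difference of the two traces in (b) for the rescaled solution. Thus every solvable channel has solutions that satisfy (b) up to an arbitrarily small error.

Take solvable channels whose cross matrices tend to $\hat H_{kj}$, and solutions whose errors tend to zero. By compactness, a subsequence of the projections converges. The limit satisfies (a) and (b).
\end{proof}

\subsection{Quantum-Proof Extractors}

We state the result of \cite{DPVR} with its definitions written out as matrix inequalities.

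\begin{theorem}[{\cite[Corollary 5.4]{DPVR}}]\label{dpvr}
There is a constant $c_0$ such that, for $1\le\mu\le n$ and $0<\eps<1/2$, there are maps $f_s:\{0,1\}^n\to\{0,1\}^\mu$, $s\in\{0,1\}^{\ell}$, with $\ell=O(\log^2(n/\eps)\log2\mu)$ and the following property. Let $\rho_x\succeq0$, $x\in\{0,1\}^n$, be matrices of any common size with total trace $1$. Suppose that $\rho_x\preceq2^{-\mu-c_0}\eps^4\,\omega$ for all $x$, where $\omega\succeq0$ has trace $1$. Then
\[
2^{-\ell}\sum_s\sum_c\Big\|\sum_{x:f_s(x)=c}\rho_x-2^{-\mu}\sum_x\rho_x\Big\|_1\le2\eps.
\]
\end{theorem}

\begin{lemma}\label{ext}
Let $n\ge4$, $N=2^n$ and $\eps=2^{-13}n^{-2}$. There are powers of two $\sigma\le\exp(C\ln^3n)$ and $1/\kappa\in[4,Cn^{10}]$ with the following property. For each $\lambda\in\{1,2,4,\dots,N\}$, put $z_\lambda=\max\{1,\kappa\lambda\}$. There are maps $f_{\lambda,s}:[N]\to[z_\lambda]$, $s\in[\sigma]$, such that all $d\times d$ matrices $M_x$ with $0\preceq M_x\preceq I/\lambda$ and $\sum_xM_x\preceq I$ satisfy
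\begin{equation}\label{eq:ext}
\frac1\sigma\sum_{s}\sum_{c}\Tr\Big(\sum_{x:f_{\lambda,s}(x)=c}M_x-\frac I{z_\lambda}\Big)_+\le\eps d.
\end{equation}
\end{lemma}
\begin{proof}
Let $1/\kappa$ be the least power of two with $\kappa\le\min\{1/4,2^{-c_0}\eps^5\}$. If $z_\lambda=1$, the left side vanishes. Otherwise use Theorem \ref{dpvr} with $2^\mu=\kappa\lambda$, repeating maps so that their number $\sigma$ is the same for all $\lambda$.

Let $M=\sum_xM_x$. If $\Tr M\le\eps d$, then \eqref{eq:ext} is trivial. Otherwise $\rho_x=M_x/\Tr M$ satisfies the hypothesis of the theorem with $\omega=I/d$. Replacing $I/z_\lambda$ by $M/z_\lambda$ can only increase the left side of \eqref{eq:ext}. After this replacement, the traces of the matrices sum to zero over $c$, so their positive parts make up half of the total trace norm. The left side is therefore at most $\eps\Tr M\le\eps d$.
\end{proof}

\section{Proof of Theorem \ref{main} for a SISO IC}\label{sec:proof}

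\subsection{Preliminary Analysis}\label{sec:prelim}

Counting equations does not settle the multi-beam case. The beamformers can have far more entries than the channel has coefficients, and the equations in \eqref{IA} can be highly dependent. Instead we apply Lemma \ref{special} to the test channel given by the next proposition. Its colors are needed only for the MIMO case.

\begin{proposition}\label{core}
Let $K,T,b$ be positive integers, and let $n\ge4$ be least with $N=2^n\ge8\max\{K,T\}$. There are diagonal $T\times T$ matrices $\hat H_{kj}$, $k\ne j$, and a coloring of these links with $b$ colors, with the following property. If subspaces $V_j,U_k\subseteq\C^T$ satisfy $U_k^\top\hat H_{kj}V_j=0$ on all links of one color, then
\[
\Phi_1\le K+\Lambda T,\qquad\text{where }\Lambda\le C\,b^C\exp(C\ln^3n).
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main} for a SISO IC]
There are finitely many tuples $(d_1,\dots,d_K)$, so it suffices to bound one that is achievable with positive probability. Delete the users with $d_k=0$. For each remaining user, keep one column $u$ of $U_k$ and one column $v$ of $V_k$ with $u^\top H_{kk}v\ne0$. This gives a single beam scheme on a Zariski open set of channels. By \cite[Theorem 3.1(a)]{SL}, such a scheme can exist on a set of positive measure only if
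\begin{equation}\label{users}
K\le(M_t+M_r)T-1 .
\end{equation}
Thus $K<2T$ and $n=O(\ln T)$.

Apply Lemma \ref{special} to the channel of Proposition \ref{core} with $b=1$. The principal submatrix of $P_j$ on $X$ is a contraction of rank $r_{V_j}(X)$, so $r_{V_j}(X)\ge\sum_{l\in X}P_j(l,l)$. The same holds for $U_k$. By (b), $\Phi_1\ge\sum_kd_k$. Hence the DoF is at most $2+\Lambda$.
\end{proof}

The idea behind Proposition \ref{core} is as follows. Each link is nonzero only on a sparse set $S$ of slots. On a suitable part of $S$, the space $V_j$ is almost the whole coordinate space: it satisfies only a few linear equations, which we call \emph{checks} (Lemma \ref{few}). The zero-forcing condition turns the receive vectors into checks. The signs on the links spread these vectors out, so that they span many checks (Lemma \ref{many}). Matroid intersection finds a density of $S$ at which both lemmas apply.

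\subsection{The Test Channel}

Take $\eps,\kappa,\sigma,z_\lambda,f_{\lambda,s}$ from Lemma \ref{ext}. A \emph{label} is a tuple $(i,o,t,s,\lambda,s')$. Here $i\in[b]$ is a color, $o\in\{\mathrm{tx},\mathrm{rx}\}$ is a side, $t\le N/4$ and $\lambda\le N$ are powers of two, and $s,s'\in[\sigma]$. Let $G\le2bn^2\sigma^2$ be the number of labels. Put
\[
\xi=\frac1{48nG},\qquad\theta=(100nG)^{-4},\qquad W_0=\big\lceil8\xi^{-2}\ln(20KG)+4n/\kappa\big\rceil .
\]
Let $q$ be the least power of two such that
\[
\eta:=\frac{4n}{\kappa q}\le\frac{\theta}{512n^2},
\]
and note that $\eta\le\eps$. Finally put $\Lambda=64n\sigma q^2W_0$. All these integers are at most $(Cbn\sigma/\kappa)^C$, so $\Lambda$ has the required size.

The labels and signs come from the next lemma, proved by random choice in Appendix \ref{app:random}.

\begin{lemma}\label{random}
(a) The links $(k,j)$, $k\ne j$, can be labeled so that the following holds for every label $h$, every $W\ge W_0$, every $J\subseteq[K]$ of size $W$ and every $a\in[-1,1]^K$:
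\[
\Big|\sum_{j\in J}\ \sum_{k:\,(k,j)\text{ has label }h}a_k-\frac WG\sum_ka_k\Big|\le\xi W\Big(W+\sum_k|a_k|\Big).
\]
The same holds with transmitters and receivers exchanged.

(b) For each $\lambda$ there are diagonal $T\times T$ matrices $D_{\lambda,c}$, $c\in[z_\lambda]$, with diagonal entries $\pm1$, such that for all $l\ne l'$,
\[
\Big|\frac1{z_\lambda}\sum_cD_{\lambda,c}(l,l)D_{\lambda,c}(l',l')\Big|^2\le\frac{4n}{z_\lambda}.
\]
\end{lemma}

\emph{Sets of slots.} Assign to the slots distinct polynomials $p_l\in\mathbb F_2[x]$ of degree less than $n$. Let $\A_t=[\sigma]\times[z_{4t}]\times\mathbb F_q\times\mathbb F_q$. For $a=(s,c,\alpha,y)\in\A_t$, put
\[
S_a=\{l\in[T]:f_{4t,s}(l)=c,\ p_l(\alpha)=y\}.
\]
Each slot lies in exactly $\sigma q$ of these sets. The size $|\A_t|$ is a power of two and is at most $\sigma q^2t$. Identify $\A_t$ with $[|\A_t|]$ in any way, and give it addition modulo $|\A_t|$.

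\emph{Classes of users.} Put $\lambda_t=|\A_t|/\kappa$ and $g_{t,s}=f_{\lambda_t,s}$, which maps users to $\A_t$. If $\lambda_t>N$, let $g_{t,s}$ be constant; this case will not be used.

\emph{The channel.} A link $(k,j)$ with label $(i,\mathrm{rx},t,s,\lambda,s')$ gets color $i$ and the matrix
\begin{equation}\label{channel}
\hat H_{kj}=I_{S_a}\,D_{\lambda,c},\qquad a=g_{t,s}(k)+g_{t,s}(j),\qquad c=f_{\lambda,s'}(k),
\end{equation}
where $I_S$ is the coordinate projection onto $S$. For the side $\mathrm{tx}$, use $c=f_{\lambda,s'}(j)$ instead. The construction is symmetric under exchanging transmitters and receivers.

\subsection{Two Bounds on the Number of Checks}

\begin{lemma}\label{few}
Let $A$ be $4t$-independent for $V$. For each $a\in\A_t$, the set $A\cap S_a$ can be split into two parts $Y^a$ and $A^a$ so that, with $\gamma^a=|A^a|-r_{V/Y^a}(A^a)$,
\[
\sum_a|Y^a|\le\sigma q\,(2\eps|A|+8\eps t),\qquad\sum_a\gamma^a\le\sigma q\,\eta|A| .
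\]
\end{lemma}
\begin{proof}
Assume $A\neq\emptyset$. Take vectors $e_l\in\C^d$ from Lemma \ref{frame}, with $\|e_l\|^2=1/(4t)$ and $d\le|A|/(4t)+1$. Write $z=z_{4t}\ge4\kappa t$ and $L_{s,c}=A\cap f_{4t,s}^{-1}(c)$, and put
\[
\delta_{s,c}=\Tr\Big(\sum_{l\in L_{s,c}}e_le_l^H-I/z\Big)_+ .
\]
By \eqref{eq:ext}, $\sum_{s,c}\delta_{s,c}\le\sigma\eps d$.

Choose $Y_{s,c}\subseteq L_{s,c}$ to maximize $\kappa|Y|/4-r_V(Y)$. Comparison with the empty set gives $r_V(Y_{s,c})\le\kappa|Y_{s,c}|/4$. Let $\Pi$ project onto the span of the $e_l$ with $l\in Y_{s,c}$. Then
\[
\frac{|Y_{s,c}|}{4t}\le\Tr\Big(\Pi\sum_{l\in L_{s,c}}e_le_l^H\Big)\le\frac{r_V(Y_{s,c})}z+\delta_{s,c}\le\frac{|Y_{s,c}|}{16t}+\delta_{s,c}.
\]
Hence $|Y_{s,c}|\le8t\delta_{s,c}$. For $a=(s,c,\alpha,y)$, set $Y^a=Y_{s,c}\cap S_a$. Then $\sum_a|Y^a|=q\sum_{s,c}|Y_{s,c}|\le8t\sigma q\eps d$, which gives the first bound.

By maximality, $A_{s,c}=L_{s,c}\setminus Y_{s,c}$ is $(4/\kappa)$-independent for $V/Y_{s,c}$. Apply Lemma \ref{frame} to this set and normalize. We obtain unit vectors $e'_l$, $l\in A_{s,c}$, with $\sum_{l'}|\langle e'_l,e'_{l'}\rangle|^2\le4/\kappa$ for each $l$.

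Write the Gram matrix of these vectors on $A^a=A_{s,c}\cap S_a$ as $I+O_a$. Its rank is at most $r_{V/Y_{s,c}}(A^a)\le r_{V/Y^a}(A^a)$. So $-1$ is an eigenvalue of $O_a$ with multiplicity at least $\gamma^a$, and $\gamma^a\le\|O_a\|_F^2$. Two distinct polynomials $p_l$ agree at fewer than $n$ points. Therefore
\[
\sum_{\alpha,y}\|O_{(s,c,\alpha,y)}\|_F^2\le4n|A_{s,c}|/\kappa=q\eta|A_{s,c}| .
\]
Summing over $s$ and $c$ gives the second bound.
\end{proof}

\begin{lemma}\label{many}
Fix $i,t,s$, a nonempty set $R\subseteq[T]$, sets of users $\mathcal I,\mathcal J$, and an integer $W\ge W_0$. For $k\in\mathcal I$, let $B_k\subseteq R$ be independent for a subspace $U_k$. For $j\in\mathcal J$, let $A_j\subseteq R$. Suppose that each $l\in R$ lies in exactly $W$ of the $B_k$ and exactly $W$ of the $A_j$.

Let $\mathcal C_j\subseteq\C^{A_j}$ be a subspace that contains $(D_{\lambda,f_{\lambda,s'}(k)}U_k)|_{A_j}$ whenever $k\in\mathcal I$ and the link $(k,j)$ has a label of the form $(i,\mathrm{rx},t,s,\lambda,s')$. Then
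\[
\sum_{j\in\mathcal J}\dim\mathcal C_j\ge\theta\,W|R| .
\]
\end{lemma}
\begin{proof}
Project everything to $\C^R$ and put $\rho=|R|$. Apply Lemma \ref{scale} with $x_k$ the indicator of $B_k$. The hypotheses and the conclusion are unchanged if all $U_k$ and $\mathcal C_j$ are multiplied by the same invertible diagonal matrix. We may therefore assume that there are matrices $0\preceq Q_k\preceq I$, with range in $U_k$, whose sum $Q$ has all diagonal entries in $[W/2,2W]$.

\emph{Choice of $\lambda$.} We have $\Tr Q\ge W\rho/2$. The eigenvalues of $Q$ are at most $K$, and those not exceeding $W/4$ sum to at most $W\rho/4$. So there is a power of two $\lambda$, with $W/4<\lambda\le N$, such that the spectral projection $\Pi$ of $Q$ for the interval $(\lambda/2,\lambda]$ satisfies $\Tr(\Pi Q)\ge W\rho/(4n)$. Since $\Pi\preceq2Q/\lambda$,
\begin{equation}\label{pi}
\Pi(l,l)\le4W/\lambda,\qquad d:=\Tr\Pi\le4W\rho/\lambda .
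\end{equation}
Write $z=z_\lambda$, which equals $\kappa\lambda$ because $W\ge4/\kappa$, and write $D_c=D_{\lambda,c}$.

\emph{Choice of $s'$.} Apply \eqref{eq:ext} on the range of $\Pi$ to the matrices $\Pi Q_k\Pi/\lambda$. Fix $s'$ for which the sum over $c$ is at most $\eps d$. Write $c(k)=f_{\lambda,s'}(k)$ and $Q^c=\sum_{c(k)=c}Q_k$.

Let $F_c\preceq\Pi$ project onto the eigenvectors of $\Pi Q^c\Pi/\lambda$, within the range of $\Pi$, whose eigenvalues are at most $2/z$. An eigenvalue $x>2/z$ satisfies $x\le2(x-1/z)$. Hence
\begin{equation}\label{F}
F_cQ^cF_c\preceq\frac{2\lambda}z\Pi,\qquad
\sum_c\Tr(Q^cF_c)\ge\Tr(\Pi Q)-2\lambda\eps d\ge\frac{W\rho}{8n}.
\end{equation}
We now estimate from both sides the sum
\[
\Sigma=\sum_{(k,j)}\Tr\big(I_{A_j}Q_kF_{c(k)}\big),
\]
taken over the links in $\mathcal I\times\mathcal J$ with label $(i,\mathrm{rx},t,s,\lambda,s')$.

\emph{Lower bound.} Put $a_k(l)=\mathrm{Re}\,(Q_kF_{c(k)})(l,l)$ for $k\in\mathcal I$, and $a_k(l)=0$ otherwise. Then $|a_k(l)|\le1$ and $\sum_{k,l}|a_k(l)|\le\sum_k\|Q_k\|_1\le2W\rho$. For each $l$, apply Lemma \ref{random}(a) to the $W$ users $j$ with $l\in A_j$. Summing over $l$ and using \eqref{F},
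\begin{equation}\label{low}
\mathrm{Re}\,\Sigma\ge\frac WG\cdot\frac{W\rho}{8n}-3\xi W^2\rho=\frac{W^2\rho}{16nG}.
\end{equation}

\emph{Upper bound.} Let $C_j\preceq I_{A_j}$ be the orthogonal projection onto $\mathcal C_j$, and let $\Gamma=\sum_j\Tr C_j$. Consider a link in the sum, with $c=c(k)$. The columns of $I_{A_j}D_cQ_k^{1/2}$ lie in $\mathcal C_j$. Since $D_c$ commutes with $I_{A_j}$ and $D_c^2=I$,
\[
\Tr(I_{A_j}Q_kF_c)=\Tr\Big[\big(I_{A_j}D_cQ_k^{1/2}\big)\big(C_jD_cF_cQ_k^{1/2}\big)^H\Big].
\]
Apply the Cauchy--Schwarz inequality, and then extend both sums of squares to all of $\mathcal I\times\mathcal J$. With $\bar\Pi=z^{-1}\sum_cD_c\Pi D_c$, the first part of \eqref{F} gives
\[
|\Sigma|^2\le\Big(\sum_j\Tr(I_{A_j}Q)\Big)\Big(2\lambda\sum_j\Tr(C_j\bar\Pi)\Big).
\]
The first factor is at most $2W^2\rho$. In the second,
\[
\sum_j\Tr(C_j\bar\Pi)\le\sqrt\Gamma\,\Big(\sum_j\|I_{A_j}\bar\Pi I_{A_j}\|_F^2\Big)^{1/2}\le\sqrt{\Gamma W}\,\|\bar\Pi\|_F .
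\]
By Lemma \ref{random}(b), \eqref{pi} and $W\ge4n/\kappa$,
\[
\lambda^2\|\bar\Pi\|_F^2\le\lambda^2\Big(\sum_l\Pi(l,l)^2+\frac{4n}{z}\,d\Big)\le16W^2\rho+\frac{16nW\rho}\kappa\le25W^2\rho .
\]
Thus $|\Sigma|^2\le20\,W^4\rho^2\sqrt{\Gamma/(W\rho)}$. Comparison with \eqref{low} gives $\Gamma/(W\rho)\ge(5120n^2G^2)^{-2}\ge\theta$.
\end{proof}

\subsection{Proof of Proposition \ref{core}}

Suppose that the zero-forcing condition holds on all links of color $i$, and that $m:=\Phi_1>K+\Lambda T$. In particular $m\ge K$ and $m\ge2T$.

\medskip\noindent\emph{Step 1: choosing the density.}
The ratio $\Phi_t/t$ equals $m$ at $t=1$, and is at most $T\le m/2$ once $t\ge K$. So some power of two $t<K$ satisfies
\begin{equation}\label{drop}
\Phi_t-\tfrac12\Phi_{2t}\ge\frac{tm}{2n}.
\end{equation}
Take a set $X$, and sets $Y_j\subseteq X$ and $Y_k'\subseteq X^c$, that attain all the minima in the definition of $\Phi_{2t}$. Put
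\[
V_j'=V_j/Y_j,\quad A_j=X\setminus Y_j,\qquad U_k'=U_k/Y_k',\quad B_k=X^c\setminus Y_k' .
\]
By minimality, $A_j$ is $2t$-independent for $V_j'$, and $B_k$ is $2t$-independent for $U_k'$. With $r_0=\sum_jr_{V_j}(Y_j)+\sum_kr_{U_k}(Y_k')$, we have
\begin{equation}\label{dual}
2t\,r_0+\sum_j|A_j|+\sum_k|B_k|=\Phi_{2t}\le2tm .
\end{equation}

Let $\Phi_t'$ be the value of $\Phi_t$ for the subspaces $V_j',U_k'$. Passing from $V$ to $V/Y$ lowers each value of $r_V^{(t)}$ by at most $t\,r_V(Y)$. By \eqref{drop} and \eqref{dual},
\[
tm\ge\Phi_t'\ge\Phi_t-t\,r_0\ge\frac{tm}{2n}.
\]
Lemma \ref{inter} gives $t$-independent sets $\tilde A_j$ for $V_j'$ and $\tilde B_k$ for $U_k'$. Each slot $l$ lies in $w(l)$ sets of each kind, and $\sum_lw(l)=\Phi_t'$. Either $X$ or $X^c$ carries half of this sum. By the symmetry between transmitters and receivers, we may assume that $\sum_{l\in X}w(l)\ge tm/(4n)$. Since $V_j'$ vanishes on $Y_j$, we have $\tilde A_j\cap X\subseteq A_j$.

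The slots with $w(l)<tm/(8nT)$ contribute less than $tm/(8n)$. Sort the other slots of $X$ by the power of two $\nu$ with $\nu\le w(l)<2\nu$. There are at most $n$ groups, so one of them, $R$, satisfies
\begin{equation}\label{zone}
\nu|R|\ge\frac{tm}{16n^2},\qquad\nu\ge\frac{tm}{16nT}.
\end{equation}
For each $l\in R$, fix a set $J_l$ of $\nu$ users $j$ with $l\in A_j$, and a set $I_l$ of $\nu$ users $k$ with $l\in\tilde B_k$.

Write $\A=\A_t$ and $W=\nu/(4|\A|)$. By \eqref{zone} and $|\A|\le\sigma q^2t$, we have $W\ge m/(64n\sigma q^2T)\ge W_0$. So $W$, being a power of two, is an integer. Also $\lambda_t=|\A|/\kappa\le\nu\le K$.

Call $(l,a_1,a_2)\in R\times\A\times\A$ a \emph{triple} if $l\in S_{a_1+a_2}$. There are $\Theta=\sigma q|\A||R|$ triples, and \eqref{zone} gives
\begin{equation}\label{unit}
\sigma q\,tm\le64n^2\,W\Theta .
\end{equation}

\medskip\noindent\emph{Step 2: restricting to the sets $S_a$.}
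Apply Lemma \ref{few} to $A_j$ and $V_j'$. This gives $Y_j^a$, $A_j^a$ and $\gamma_j^a$. Put $V_j^a=V_j'/Y_j^a$. By \eqref{dual} and \eqref{unit},
\begin{equation}\label{upper}
\sum_{j,a}\gamma_j^a\le2\eta\,\sigma q\,tm\le128n^2\eta\,W\Theta\le\tfrac14\theta\,W\Theta .
\end{equation}

The set $B_k^+=B_k\cup(\tilde B_k\cap R)$ is $3t$-independent for $U_k'$, and the union is disjoint. Apply Lemma \ref{few} to it, and call the resulting quantities $\bar Y_k^a$ and $\bar\gamma_k^a$. Then
\[
r_{U_k'}(B_k^+\cap S_a)\ge|B_k^+\cap S_a|-|\bar Y_k^a|-\bar\gamma_k^a .
\]
Put $U_k^a=U_k'/(B_k\cap S_a)$. Passing to $U_k^a$ lowers this rank by at most $|B_k\cap S_a|$. Hence $\tilde B_k\cap R\cap S_a$ contains a set $B_k^a$ that is independent for $U_k^a$ and omits at most $|\bar Y_k^a|+\bar\gamma_k^a$ of its elements.

For $l\in R\cap S_a$, say that $j\in J_l$ is \emph{lost} at $(l,a)$ if $l\notin A_j^a$. Say that $k\in I_l$ is \emph{lost} at $(l,a)$ if $l\notin B_k^a$. We have $\sum_j|A_j|+\sum_k|B_k^+|\le3tm$ and $K\le m$. By Lemma \ref{few} and \eqref{unit}, the total number of losses is at most
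\begin{equation}\label{lost}
\sigma q\big((2\eps+\eta)3tm+16\eps tK\big)\le25\eps\,\sigma q\,tm\le\tfrac15W\Theta .
\end{equation}

\medskip\noindent\emph{Step 3: splitting the users.}
Apply \eqref{eq:ext} with $\lambda=\lambda_t$, $d=1$, and $M_j=1/\nu$ for $j\in J_l$ and $M_j=0$ otherwise. The map $g_{t,s}$ splits $J_l$ into $|\A|$ classes of average size $4W$. The total shortfall of the classes below this average equals their total excess above it. Averaged over $s$, the excess is at most $\eps\nu$. So, on average over $s$, at most a fraction $2\eps$ of the classes have fewer than $2W$ members. The same holds for $I_l$.

Fix $s$ for which the sum of these two fractions, averaged over $l\in R$, is at most $4\eps$. Write $g=g_{t,s}$. Each pair $(l,a_1)$ lies in exactly $\sigma q$ triples, and so does each pair $(l,a_2)$. Hence all but $4\eps\Theta$ triples satisfy
\begin{equation}\label{classes}
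|I_l\cap g^{-1}(a_1)|\ge2W,\qquad|J_l\cap g^{-1}(a_2)|\ge2W .
\end{equation}

Call a triple \emph{good} if each of the two classes in \eqref{classes} has at least $W$ members that are not lost at $(l,a_1+a_2)$. Each loss belongs to exactly one triple, because the user determines one of $a_1,a_2$ and the index $a$ determines their sum. A triple that satisfies \eqref{classes} but is not good has more than $W$ losses. By \eqref{lost}, there are at most $\Theta/5$ such triples. So at least $\Theta/2$ triples are good.

\medskip\noindent\emph{Step 4: counting the checks.}
Fix $a_1,a_2$. Put $a=a_1+a_2$, $\mathcal I=g^{-1}(a_1)$ and $\mathcal J=g^{-1}(a_2)$. Let $R_{a_1a_2}$ be the set of $l$ for which $(l,a_1,a_2)$ is good.

Consider a link $(k,j)\in\mathcal I\times\mathcal J$ with a label of the form $(i,\mathrm{rx},t,s,\lambda,s')$. By \eqref{channel}, its matrix is $I_{S_a}D$ with $D=D_{\lambda,f_{\lambda,s'}(k)}$. Every $u\in U_k^a$ vanishes on $S_a\setminus X$. Every $v\in V_j^a$ vanishes on $(S_a\cap X)\setminus A_j^a$. The zero-forcing condition therefore reads
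\[
\sum_{l\in A_j^a}u(l)\,D(l,l)\,v(l)=0 .
\]
So $(DU_k^a)|_{A_j^a}$ lies in the annihilator of $V_j^a|_{A_j^a}$. This annihilator has dimension $\gamma_j^a$ and does not depend on $k$.

By goodness, we can shrink the sets $A_j^a$ ($j\in\mathcal J$) and $B_k^a$ ($k\in\mathcal I$) to subsets of $R_{a_1a_2}$, so that each slot of $R_{a_1a_2}$ lies in exactly $W$ sets of each kind. Let $\mathcal C_j$ be the projection of the annihilator to the shrunken set $A_j^a$. Lemma \ref{many} gives
\[
\sum_{j\in g^{-1}(a_2)}\gamma_j^{a_1+a_2}\ge\theta\,W|R_{a_1a_2}| ,
\]
which also holds trivially if $R_{a_1a_2}$ is empty. Summing over $a_1$ and $a_2$, we obtain $\sum_{j,a}\gamma_j^a\ge\frac12\theta W\Theta$. This contradicts \eqref{upper}. \qed

\section{Proof of Proposition \ref{lower}}\label{sec:lower}

Let $k_0=\min\{K,\lfloor\sqrt{\log_4T}\rfloor\}$. If $k_0\le1$, serve one user. Otherwise serve $k_0$ users, and regard their $e=k_0(k_0-1)$ cross gains as variables. There are $d=\binom{2e-1}e$ monomials of degree less than $e$, and $2d$ monomials of degree at most $e$.

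Use $T_0=3d\le4^{k_0^2}\le T$ slots. Let every $V_j$ be spanned by the monomials of degree less than $e$, evaluated in these slots. At receiver $k$, the interference lies in the span of the $2d$ monomials of degree at most $e$. The desired signal is spanned by $d$ further monomials, each containing the direct gain. Distinct monomials are linearly independent functions, so these $3d$ vectors are independent with probability one. Hence \eqref{IA} is solvable, with DoF $k_0/3$ on $T_0$ slots. Repeating the scheme on $\lfloor T/T_0\rfloor\ge T/(2T_0)$ disjoint groups of slots gives DoF at least $k_0/6$. \qed

\appendix
\section{Proof of Lemma \ref{random}}\label{app:random}

(a) Label all $K^2$ pairs independently and uniformly. Fix a label $h$ and sets $I,J\subseteq[K]$ with $|J|=W\ge W_0$ and $I\ne\emptyset$, and put $u=|I|+W$. By Hoeffding's inequality, the number of pairs in $I\times J$ with label $h$ differs from $|I|W/G$ by more than $\xi Wu/4$ with probability at most
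\[
2\exp(-\xi^2Wu/8)\le2(20KG)^{-u}.
\]
There are at most $(2K)^u$ pairs $(I,J)$ with a given $u$. Over all labels and both orientations, the total failure probability is at most $4G\sum_{u\ge1}(10G)^{-u}<1$. Fix a labeling with no failure.

Deleting the pairs with $k=j$ changes each count by at most $W\le\xi Wu/4$. So each count is within $\xi W(|I|+W)/2$ of $|I|W/G$. Now write
\[
a_k=\int_0^1\big(\mathbf 1[a_k>x]-\mathbf 1[a_k<-x]\big)\,dx
\]
and integrate this estimate over the two families of level sets. The total error is at most $\frac12\xi W(\sum_k|a_k|+2W)$.

(b) Choose the signs independently and uniformly. By Hoeffding's inequality, a given pair $l\ne l'$ fails with probability at most $2e^{-2n}$. There are at most $4^n/2$ pairs, and $4<e^2$. \qed

\section{Proof of Theorem \ref{main}: General Case (MIMO IC)}\label{app:mimo}

As in Section \ref{sec:prelim}, we may assume \eqref{users}. Apply Proposition \ref{core} with $b=M_tM_r$. Identify the colors with the pairs $(\alpha,\beta)$ of a receive antenna and a transmit antenna. Give a link of color $(\alpha,\beta)$ the MIMO channel whose block in slot $l$ has the entry $\hat H_{kj}(l,l)$ in position $(\alpha,\beta)$ and zeros elsewhere. Lemma \ref{special} gives subspaces $V_j,U_k$ for this channel.

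Let $V_j^\beta,U_k^\alpha\subseteq\C^T$ be their projections to antennas $\beta$ and $\alpha$. Then $(U_k^\alpha)^\top\hat H_{kj}V_j^\beta=0$ on all links of color $(\alpha,\beta)$.

Let $x_\beta(l)$ be the diagonal entry of $\sum_jP_j$ at slot $l$ and antenna $\beta$. Define $y_\alpha(l)$ likewise from $\sum_kQ_k$. By Lemma \ref{special}(b), $\sum_\beta x_\beta(l)=\sum_\alpha y_\alpha(l)=:w(l)$, and $\sum_lw(l)=\sum_kd_k$. When $w(l)>0$ we have $\min\{x_\beta(l),y_\alpha(l)\}\ge x_\beta(l)y_\alpha(l)/w(l)$. Summing over $\alpha,\beta,l$ shows that some color satisfies
\[
\sum_l\min\{x_\beta(l),y_\alpha(l)\}\ge\frac1b\sum_kd_k .
\]
For every $X\subseteq[T]$,
\[
\sum_jr_{V_j^\beta}(X)+\sum_kr_{U_k^\alpha}(X^c)\ge\sum_{l\in X}x_\beta(l)+\sum_{l\notin X}y_\alpha(l)\ge\frac1b\sum_kd_k .
\]
By Proposition \ref{core} and \eqref{users}, the DoF is at most $b(M_t+M_r+\Lambda)$. Finally, $n\le C\ln(3b)\ln T$, so $\exp(C\ln^3n)\le C'b\exp(C'(\ln\ln T)^3)$ for an absolute constant $C'$. This proves the theorem. \qed

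\end{document}
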